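# Mutations, Fixed Rings and Wild Automorphisms of Tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be a complex algebraic torus of dimension $n$. A conjecture attributed to Corti predicts that every birational map of $T$ preserving the invariant volume form is a product of mutations and monomial maps. This is known to hold for $n=2$ and to fail for $n\geq 4$. We show that it fails in the remaining dimension $n=3$, even if all maps of a given bounded degree are added to the generators. Our examples exist in every dimension $n\geq3$ and can be defined over $\mathbb Q$.

We also answer the symplectic version of the question, which is the one that arises for cluster varieties: in every even dimension at least 4 there are birational symplectomorphisms which are not products of symplectic mutations and monomial maps. Finally, we lift these maps to wild automorphisms of $q$-division rings. All of the examples come from restricting an elementary automorphism to a fixed ring.

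## 1 Introduction

### 1.1 Overview

The torus $\mathbb G_m^n$ carries the volume form $\Omega=d\log x_1\wedge\dots\wedge d\log x_n$. Two kinds of birational map visibly preserve it up to sign: monomial maps, and the *mutations* $x_1\mapsto f(x_2,\dots,x_n)x_1$. Mutations glue together the torus charts used in cluster theory and mirror symmetry [GHK, HK], and one would like to know whether any two charts can be joined by them.

**Conjecture 1.1** (attributed to Corti; see [CK, HK]). *Over $\mathbb C$, every birational self-map of $\mathbb G_m^n$ which preserves $\Omega$ up to sign is a product of mutations and monomial maps.*

For $n=2$ this was conjectured by Usnich [U] and proved by Blanc [B]. Loginov and Zhang [LZ] adapted the motivic invariants of Lin and Shinder [LS] to volume-preserving maps, and their results rule out the conjecture for $n\geq4$. The invariants of [LS] vanish for complex threefolds, and the three-dimensional examples of [LZ] need a field which is not algebraically closed.

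In cluster theory the torus carries a symplectic form, and one only allows maps which preserve it. This gives a second version of the question. The closest result that we know is due to Zhou [Z], who found two inequivalent cluster structures on one variety. That example concerns mutations at the vertices of a given quiver, whereas we allow every lattice direction and arbitrary coefficients. To our knowledge, both the symplectic question and the case $n=3$ of Conjecture 1.1 have remained open.

Our starting point is an idea from Fryer's thesis [F]. The $q$-division ring $D$ has involutions whose fixed rings are again copies of $D$. A very simple automorphism which commutes with such an involution therefore restricts to a new automorphism of $D$, and this may be far from simple in the new generators. One such restriction is proposed in [F, §3.3] as a candidate for a wild automorphism. We carry out this construction with extra variables and, as in [F, Chapter 4], move between $D$ and its semi-classical limit.

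The new ingredient is a way of proving wildness. We place our map in a family tending to the identity and examine the poles of its derivative. For a tame family, these can only lie along divisors which some sequence of mutations turns into cylinders. We show that our divisors are not of this kind by means of quaternion algebras, in the manner of Artin and Mumford [AM]. Maps preserving a conic bundle also underlie the quotients of Cremona groups found by Blanc, Lamy and Zimmermann [BLZ], but we will not need their results or the minimal model program.

### 1.2 Notation

We treat birational maps as automorphisms of a rational function field $F=\mathbb K(\mathbf x)$, in one of two settings.

**(V)** Here $\mathbf x=(x_1,\dots,x_n)$. A *chart* is an $n$-tuple of generators of $F$ whose volume form is $\pm\Omega$. A *monomial move* replaces each $x_i$ by $c_i\prod_j x_j^{a_{ij}}$, where $c_i\in\mathbb K^\times$ and $(a_{ij})\in GL_n(\mathbb Z)$. A *mutation* replaces $x_1$ by $f(x_2,\dots,x_n)x_1$, where $f$ is a non-zero rational function.

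**(S)** Here $\mathbf x=(x_1,y_1,\dots,x_n,y_n)$ and $\omega=\sum_i d\log x_i\wedge d\log y_i$. A chart is a $2n$-tuple of generators giving the same form $\omega$. Monomial moves must have matrix in $Sp_{2n}(\mathbb Z)$, and mutations have the form $x_1\mapsto f(y_1)x_1$.

Mutations in other lattice directions are conjugate to these by monomial maps, so they give nothing new.

A chart is *tame* if it can be reached from $\mathbf x$ by monomial moves and mutations. An automorphism $\phi$ preserving the form is *tame* if the chart $\phi(\mathbf x)$ is tame, and *wild* otherwise. Equivalently, the tame automorphisms are the products of mutations and monomial maps.

We identify a prime divisor $P$ with its valuation $\operatorname{ord}_P$. We say that $P$ *lies in* a chart if it is defined by an irreducible Laurent polynomial in that chart. It is a *cylinder* there if this polynomial can be chosen to involve only $x_2,\dots,x_n$ in setting (V), or only $y_1$ in setting (S).

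### 1.3 Results on tori

Say that an automorphism has *degree at most $e$* if its coordinates, and those of its inverse, are quotients of polynomials of degree at most $e$.

**Theorem 1.2** (Theorems 4.3 and 4.4).

1. *For every field of characteristic zero and every $n\geq3$, there is a wild volume-preserving automorphism in $n$ variables, defined over $\mathbb Q$.*
2. *Over $\mathbb C$ and for $n=3$, the tame automorphisms together with all volume-preserving automorphisms of degree at most $e$ generate a proper subgroup, for every $e$.*

Together with [B], this shows that Conjecture 1.1 holds if and only if $n\leq2$.

**Theorem 1.3** (Theorem 5.3). *Let $n\geq2$, and let $\epsilon\in\mathbb C$ be transcendental. Put $A=x_1x_2$, $B=y_1y_2$, $G=A+B-1$ and $H=G^2-4AB$. Then*

$$x_i\mapsto x_i\,\frac{G^2+\epsilon^2H+2\epsilon G(2B-G)}{G^2-\epsilon^2H},\qquad y_i\mapsto y_i\,\frac{G^2+\epsilon^2H+2\epsilon G(G-2A)}{G^2-\epsilon^2H}\qquad(i=1,2),\tag{1.1}$$

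*with the other variables fixed, is a wild automorphism in setting (S).*

### 1.4 Results on $q$-division rings

Write $D=k_q(x,y)$ for the division ring of fractions of the quantum plane $xy=qyx$ over a field $k$. Let $D^{(n)}$ be the corresponding division ring over $\mathbb C$ on $n$ mutually commuting pairs $(x_i,y_i)$.

An automorphism of either ring is *tame* if it is a product of inner automorphisms, automorphisms sending the generators to scalar multiples of monomials, and maps $x_1\mapsto f(y_1)x_1$. For a single pair this is the group studied in [AC] and [F].

**Theorem 1.4** (Theorem 6.2). *Let $q\in\mathbb C$ be transcendental.*

1. *The division ring $D^{(n)}$ has wild automorphisms for every $n\geq2$.*
2. *The division ring $D$ over the ground field $k=\mathbb C(z)$ has wild $k$-algebra automorphisms.*

## 2 Background Material

This section collects the two tools that we need: generators for one fixed ring, and the ramification of quaternion algebras.

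### 2.1 The fixed ring $D^\tau$ and its semi-classical limit

Let $\tau$ be the involution $x\mapsto x^{-1}$, $y\mapsto y^{-1}$. In both the commutative and the $q$-commuting case we put

$$\lambda=y+y^{-1},\qquad \sigma=y-y^{-1},\qquad \Delta=\sigma^2=\lambda^2-4,$$

$$u=(x-x^{-1})\sigma^{-1},\qquad v=(xy-x^{-1}y^{-1})\sigma^{-1}.$$

**Theorem 2.1** ([SV, §13.6]; see also [F, §3.2]). *Let $k$ have characteristic zero and let $q\in k^\times$ not be a root of unity. Then $uv=qvu$ and $D^\tau=k_q(u,v)$.*

The commutative version is in [F, §4.2]. We include a proof, since we need it in odd characteristic too.

**Lemma 2.2.** *If $\operatorname{char}k\neq2$, then $k(x,y)^\tau=k(u,v)$. Moreover,*

$$\lambda=\frac{u^2+v^2-1}{uv},\qquad x+x^{-1}=2v-\lambda u,\qquad xy+x^{-1}y^{-1}=\lambda v-2u,$$

*and $d\log u\wedge d\log v=d\log x\wedge d\log y$.*

*Proof.* The three formulas follow from $x=v-y^{-1}u$ and $x^{-1}=v-yu$. Hence $y$ has degree at most 2 over $k(u,v)$ and generates $k(x,y)$ over it, which identifies the fixed field.

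With $\theta_x=x\,\partial/\partial x$ and $\theta_y=y\,\partial/\partial y$, we find that

$$\sigma\theta_xu=2v-\lambda u,\qquad \sigma\theta_xv=\lambda v-2u,\qquad \sigma\theta_yu=-\lambda u,\qquad \sigma\theta_yv=-2u.$$

Therefore $\theta_xu\,\theta_yv-\theta_yu\,\theta_xv=\sigma^{-2}(\lambda^2-4)uv=uv$. ∎

### 2.2 Quaternion algebras

Let $K$ be a field of characteristic not 2, and write $(a,b)$ for the Brauer class of a quaternion algebra over $K$. This symbol is bimultiplicative. It vanishes if and only if $b$ is a norm from $K(\sqrt a)$, if and only if the conic $aX^2+bY^2=Z^2$ has a $K$-point.

Let $w$ be a discrete valuation with residue characteristic not 2. The class $(a,b)$ is *ramified* at $w$ if the residue of $(-1)^{w(a)w(b)}a^{w(b)}b^{-w(a)}$ is not a square. This depends only on the class, and it cannot happen if $a$ or $b$ is a square in the completion of $K$.

The next result combines purity with the vanishing of the Brauer group of $(\mathbb P^1)^n$; see [CTS, Chapters 3 and 6].

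**Theorem 2.3.** *Let $k$ be algebraically closed of characteristic not 2. Every non-zero quaternion class over $k(x_1,\dots,x_n)$ is ramified along some prime divisor of $(\mathbb P^1)^n$.*

## 3 Twisting a Fixed Ring

We now construct our automorphisms and give the test which will be applied to them.

### 3.1 The construction

Let $z$ be a possibly empty tuple of further variables, all fixed by $\tau$.

**Lemma 3.1.** *Let $\operatorname{char}\mathbb K=0$, let $0\neq h\in\mathbb K(\lambda,z)$ and $\epsilon\in\mathbb K$, and set*

$$f=\frac{h+\epsilon\sigma}{h-\epsilon\sigma}.$$

*The mutation $x\mapsto fx$ of $\mathbb K(x,y,z)$ restricts to a volume-preserving automorphism $\phi$ of $\mathbb K(u,v,z)$. It fixes $z$, and*

$$\phi(u)=\frac{(h^2+\epsilon^2\Delta)u+2\epsilon h(2v-\lambda u)}{h^2-\epsilon^2\Delta},\qquad \phi(v)=\frac{(h^2+\epsilon^2\Delta)v+2\epsilon h(\lambda v-2u)}{h^2-\epsilon^2\Delta}.\tag{3.1}$$

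*Proof.* Since $\tau(f)=f^{-1}$, the mutation commutes with $\tau$. It therefore restricts to the fixed field, where it preserves the volume form by Lemma 2.2. For (3.1), substitute

$$f^{\pm1}=\frac{h^2+\epsilon^2\Delta\pm2\epsilon h\sigma}{h^2-\epsilon^2\Delta}$$

into the definitions of $u$ and $v$, and use Lemma 2.2 again. ∎

### 3.2 A test for wildness

Let $\mathbb K$ have a valuation ring $\mathfrak o$, with maximal ideal $\mathfrak m$ and residue field $k$. A polynomial over $\mathfrak o$ is *primitive* if it is non-zero modulo $\mathfrak m$. Every non-zero polynomial over $\mathbb K$ is a scalar multiple of a primitive one.

The *Gauss valuation* $\nu$ on $F=\mathbb K(\mathbf x)$ extends the valuation of $\mathbb K$ and gives primitive polynomials value zero. Its residue field is $\bar F=k(\mathbf x)$, and we denote residues by bars. The following definition and proposition apply in both settings (V) and (S).

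**Definition 3.2.** A prime divisor of $\bar F$ is *rigid* if it lies in the initial chart and is not a cylinder in any tame chart of $\bar F$.

**Proposition 3.3.** *Let $P$ be a rigid divisor of $\bar F$, let $0\neq\epsilon\in\mathfrak m$, and let $\phi$ be an automorphism of $F$ preserving the form. Suppose that for some entry $\xi$ of $\mathbf x$, the element $(\phi(\xi)-\xi)/\epsilon$ has $\nu\geq0$ and its residue has a pole along $P$. Then $\phi$ is wild.*

*Proof.* Call a chart $\mathbf x'$ of $F$ *good* if its entries have value zero and their residues form a chart of $\bar F$ in which $P$ lies. Primitive polynomials in a good chart have non-zero residue. For a good chart define

$$R(\mathbf x')=\{p/p' : p,p'\in\mathfrak o[\mathbf x'^{\pm1}],\ \operatorname{ord}_P\bar p'=0\}.$$

This is a local ring, whose units are those of its elements with residue a unit at $P$. Consequently, for good charts $\mathbf x'$ and $\mathbf x''$,

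$$\text{if the entries of }\mathbf x''\text{ are units of }R(\mathbf x'),\text{ then }R(\mathbf x'')\subseteq R(\mathbf x').\tag{3.2}$$

We claim that every tame chart, after its entries are rescaled by elements of $\mathbb K^\times$, is a good chart $\mathbf x'$ whose residue chart is tame and which satisfies $R(\mathbf x')=R(\mathbf x)$.

We use induction on the number of moves. Rescaling a chart only changes the coefficients of the next move, so we may start from the rescaled chart $\mathbf x'$. A monomial move can be rescaled to have coefficients 1, and it then leaves $\mathfrak o[\mathbf x'^{\pm1}]$ unchanged. The claim is clear in this case.

A mutation can be rescaled to the form $x_1''=x_1'\,p/p'$, where $p$ and $p'$ are primitive polynomials in the permitted variables. If $\bar p$ or $\bar p'$ vanished along $P$, then the equation of $P$ would divide it, and $P$ would be a cylinder in a tame chart. Hence both are units at $P$.

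The residues of $\mathbf x''$ are obtained from those of $\mathbf x'$ by the mutation with factor $\bar p/\bar p'$. This is an isomorphism of the two tori where $\bar p\bar p'\neq0$, so $P$ lies in the new residue chart and $\mathbf x''$ is good. Since $p$ and $p'$ do not involve the variable that was changed, they are units of both $R(\mathbf x')$ and $R(\mathbf x'')$. These rings are equal by (3.2), which proves the claim.

Now suppose that $\phi$ is tame. By the claim, $\phi(\xi)$ is a scalar multiple of a unit of $R(\mathbf x)$. The hypothesis gives $\nu(\phi(\xi))=0$, so the scalar is a unit of $\mathfrak o$. We may therefore write

$$\phi(\xi)-\xi=p/p',\qquad p,p'\in\mathfrak o[\mathbf x^{\pm1}],\quad \operatorname{ord}_P\bar p'=0.$$

As $\nu(p)\geq\nu(\epsilon)$, all coefficients of $p$ are divisible by $\epsilon$. The residue of $(\phi(\xi)-\xi)/\epsilon$ is then $\overline{(p/\epsilon)}\big/\bar p'$, which has no pole along $P$. This is a contradiction. ∎

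## 4 Volume-Preserving Maps

The aim of this section is to prove Theorem 1.2. We first find a divisor which lies in every chart, and then twist along it.

Fix $n\geq3$ and let $z=(z_1,\dots,z_{n-2})$. For integers $N\geq2$ and $\kappa\geq1$ define

$$r=\kappa\Big(1+\sum_j(z_j^N+z_j^{-N})\Big),\qquad h=r^2-z_1\Delta.\tag{4.1}$$

Let $k$ be algebraically closed. We assume either that $\operatorname{char}k=0$, or that $N=2$, $\kappa=1$ and $\operatorname{char}k>2n$. Write

$$\tilde K=k(x,y,z),\qquad K=\tilde K^\tau=k(u,v,z),$$

so that $\tilde K=K(\sigma)$. Let $\tilde T$ be the torus with coordinates $x,y,z$. By Lemma 2.2 its volume form agrees with the volume form $\Omega$ of the chart $(u,v,z)$.

### 4.1 A divisor which lies in every chart

**Lemma 4.1.**

1. *The function $r$ and its differential have no common zero on $\tilde T$.*
2. *The Laurent polynomial $h$ defines a prime divisor $\tilde P$ of $\tilde T$.*
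3. *Let $P$ be the restriction of $\operatorname{ord}_{\tilde P}$ to $K$. Then the class $\beta=(\Delta,h)$ is ramified at $P$.*

*Proof.* (1) Where $dr=0$, each $z_j^N$ equals $\pm1$. There $r/\kappa$ is an odd integer of absolute value less than $2n$, so $r\neq0$.

(2) Neither $z_1$ nor $z_1(r^2+4z_1)$ is a square in $k(z)$, since both have odd order along $z_1=0$. If $r^2+4z_1=s^2$, then $s$ is a Laurent polynomial and $(s-r)(s+r)=4z_1$. Both factors would be monomials, which is impossible because $r$ has at least three terms.

A root $y$ of $h$ over $k(z)$ satisfies $\sigma^2=r^2/z_1$ and $\lambda^2=(r^2+4z_1)/z_1$, and so it generates an extension of degree 4. Since $y^2h$ is a quartic in $y$ whose leading coefficient is a unit, $h$ is irreducible.

(3) The involution $\tau$ preserves $\tilde P$ and acts trivially on $k(P)$. The element $\sigma$ is a unit at $\tilde P$ and $\tau(\sigma)=-\sigma$. Hence $\Delta$ is a unit whose residue is not a square in $k(P)$. As $\operatorname{ord}_Ph=1$, the class is ramified. ∎

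**Proposition 4.2.** *The divisor $P$ lies in every chart of $K$, and it is not a cylinder in any of them.*

*Proof.* Fix a chart, and use it to identify $K$ with the function field of $(\mathbb P^1)^n$. By Lemma 4.1 and Theorem 2.3, the class $\beta$ is ramified along some prime divisor $E$ of $(\mathbb P^1)^n$. Write $w=\operatorname{ord}_E$. Put $\ell=1$ if $E$ meets the torus and $\ell=0$ if $E$ is a boundary divisor. We will show that $\ell=1$ and $E=P$.

*Step 1: $x$ and $y$ are units.* The element $h$ is a norm from $K(\sqrt{z_1\Delta})$, so

$$\beta=(\Delta,h)=(z_1,h).$$

As $\beta$ is ramified, neither $\Delta$ nor $h$ is a square in the completion of $K$ at $w$. In particular $w$ has a unique extension to $\tilde K$, with values in $\frac12\mathbb Z$, which we also call $w$. It is $\tau$-invariant, and hence $w(x)=w(y)=0$ and $w(\Delta)\geq0$.

*Step 2: an inequality.* We claim that for all $f_1,\dots,f_n\in\tilde K^\times$,

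$$w\left(\frac{d\log f_1\wedge\dots\wedge d\log f_n}{\Omega}\right)\geq-\ell.\tag{4.2}$$

Choose local coordinates $t,s_2,\dots,s_n$ at the generic point of $E$, with $E=\{t=0\}$. Each of the derivations $t\,\partial/\partial t$ and $\partial/\partial s_i$ satisfies $w(\partial g)\geq w(g)$ on $K$.

The same inequality holds on $\tilde K$. Indeed, $\partial\sigma=\sigma\,\partial\Delta/(2\Delta)$, and $\tau$-invariance gives $w(g_0+g_1\sigma)=\min\{w(g_0),w(g_1\sigma)\}$ for $g_0,g_1\in K$.

Evaluate both forms in (4.2) on these $n$ derivations. The numerator has value at least 0. The form $\Omega$ is, up to sign, the standard form of our chart, so it has value exactly $\ell$. This proves (4.2).

*Step 3: the $z_j$ are units.* Suppose that $M=\max_j|w(z_j)|$ is positive, and that it is attained at the index $j$. Apply (4.2) to the list $x,y,z$ with $z_j$ replaced by $r$. The quotient is $\kappa N(z_j^N-z_j^{-N})/r$, and so $w(r)\leq1-NM$. Therefore

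$$w(r^2)\leq2-4M<-M\leq w(z_1\Delta).$$

This makes $h=r^2(1-z_1\Delta/r^2)$ a square in the completion, contrary to Step 1.

*Step 4: identifying $E$.* By Steps 1 and 3, the valuation $w$ has a centre $Z$ on $\tilde T$. Since $z_1$ is a unit and $(z_1,h)$ is ramified, we have $w(h)>0$. Thus $Z\subseteq\tilde P$.

Let $f_1,\dots,f_c$ be any regular system of parameters at the generic point of $Z$. Complete it by units $f_{c+1},\dots,f_n$ to a system of local coordinates. The quotient in (4.2) is then a unit divided by $f_1\cdots f_c$, so

$$w(f_1)+\dots+w(f_c)\leq\ell\leq1.\tag{4.3}$$

Suppose that $w(\Delta)$ is odd. Then $w(\sigma)\geq\frac12$. Also $w(h)>0$ forces $w(r)>0$, and hence $w(r)\geq1$ because $r\in K$. By Lemma 4.1(1), the differentials of $\sigma$ and $r$ are independent wherever both functions vanish. We may therefore take $f_1=\sigma$ and $f_2=r$, which contradicts (4.3).

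So $w(\Delta)$ is even, and $w$ takes integer values on $\tilde K$. Now (4.3) gives $c=\ell=1$. Thus $Z=\tilde P$ and $E=P$, and $P$ lies in the chart.

Finally, suppose that $P$ were defined by $g(x_2',\dots,x_n')$ in some chart $\mathbf x'$. Then $P$ would not lie in the chart $(gx_1',x_2',\dots,x_n')$, whose first entry vanishes along it. This contradicts what we have just proved. ∎

### 4.2 Wild automorphisms

**Theorem 4.3.** *Let $\mathbb K$ have characteristic zero and let $n\geq3$. Take $h$ as in (4.1), with $N=2$ and $\kappa=1$. Suppose that $\epsilon\in\mathbb K$ is either a prime number greater than $2n$ or transcendental over $\mathbb Q$. Then the automorphism $\phi$ of (3.1) is wild.*

*Proof.* We may replace $\mathbb K$ by its algebraic closure. Extend to $\mathbb K$ the $\epsilon$-adic valuation of $\mathbb Q$ or of $\mathbb Q(\epsilon)$, as appropriate. The residue field $k$ is algebraically closed, of characteristic $\epsilon$ or 0 respectively, and so $P$ is rigid by Proposition 4.2.

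The elements $\lambda$, $\Delta$ and $h$ are Laurent polynomials in $u,v,z$ with integer coefficients. By (3.1),

$$\frac{\phi(u)-u}{\epsilon}=\frac{2\epsilon\Delta u+2h(2v-\lambda u)}{h^2-\epsilon^2\Delta}.$$

The residue of this element is $2(2v-\lambda u)/h=2(x+x^{-1})/h$. Since $h$ does not involve $x$, it has a pole along $P$. Now apply Proposition 3.3. ∎

**Theorem 4.4.** *Let $\mathbb K=\mathbb C$, $n=3$ and $e\geq1$. The tame automorphisms and the volume-preserving automorphisms of degree at most $e$ together generate a proper subgroup of the volume-preserving automorphisms.*

*Proof.* Take $N=e^2+1$. Choose $\kappa$ so that $r^2+4z$ has only simple zeros. This excludes only the finitely many $\kappa$ for which $-4/\kappa^2$ is a critical value of $(r/\kappa)^2/z$. Let $\epsilon$ be transcendental, and choose $\phi$ and the valuation as in Theorem 4.3, using this new $h$.

The field $k(P)$ contains the function field of the curve $C:\ z\lambda^2=r^2+4z$. This double cover of the line has $4N+2$ branch points, so its genus is $2N$.

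Suppose that a non-zero polynomial of degree at most $e$, in some chart, vanished along $P$. A general plane section of $P$ would be a plane curve of degree at most $e$ dominating $C$. This would give $2N\leq(e-1)(e-2)/2$, which is false. Hence no such polynomial exists.

We now repeat the induction in Proposition 3.3. We no longer ask that the residue charts be tame, since Proposition 4.2 applies to all charts. We need only treat one further kind of move, in which a good chart $\mathbf x'$ is replaced by a chart $\mathbf x''$ related to it by a map of degree at most $e$.

After rescaling, each $x_j''$ is a quotient of primitive polynomials of degree at most $e$ in $\mathbf x'$. By the previous paragraph it is a unit of $R(\mathbf x')$. The identity

$$\det\big(x_i'\,\partial\log x_j''/\partial x_i'\big)=\pm1$$

reduces modulo $\mathfrak m$. The residues of $\mathbf x''$ are therefore algebraically independent and have volume form $\pm\Omega$.

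It follows that primitive polynomials in $\mathbf x''$ have value zero. Every element of value zero is then a quotient of two such polynomials, so the residues of $\mathbf x''$ generate $\bar F$. They form a chart, and $P$ lies in it by Proposition 4.2.

Thus $\mathbf x''$ is good, and $R(\mathbf x'')\subseteq R(\mathbf x')$ by (3.2). The inverse map also has degree at most $e$, which gives the reverse inclusion. The rest of the proof of Proposition 3.3, and the residue computation in Theorem 4.3, apply unchanged. Hence $\phi$ is not in the subgroup. ∎

## 5 Symplectic Maps

A symplectic twist cannot depend on extra variables $z$ in the way allowed in §4. We instead take $h=\lambda$, and bring in new variables by passing to a second fixed field.

Let $V=(\mathbb Z/2)^2$ act on $\mathbb K(u,v,s,t)$, with one generator negating $u$ and $s$ and the other negating $v$ and $t$. Its fixed field is generated by

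$$x_1=us,\qquad y_1=vt^{-1},\qquad x_2=us^{-1},\qquad y_2=vt,\tag{5.1}$$

and a direct expansion gives

$$\sum_{i=1}^2d\log x_i\wedge d\log y_i=2\,(d\log u\wedge d\log v-d\log s\wedge d\log t).\tag{5.2}$$

**Lemma 5.1.** *Take $h=\lambda$ in Lemma 3.1, and extend $\phi$ by fixing $s$ and $t$. Then $\phi$ restricts to a symplectic automorphism $\Phi$ of $\mathbb K(x_1,y_1,x_2,y_2)$, given by (1.1).*

*Proof.* For this choice of $h$, the function $f$ is even in $y$. The mutation $x\mapsto fx$ therefore commutes with $x\mapsto-x$ and with $y\mapsto-y$. These maps send $(u,v)$ to $(-u,-v)$ and $(-u,v)$ respectively, so $\phi$ commutes with $V$. It preserves $d\log u\wedge d\log v$, and hence the form (5.2).

Finally, $A=u^2$, $B=v^2$ and $\lambda=G/(uv)$. Substituting these into (3.1) gives (1.1). ∎

**Lemma 5.2.** *Let $k$ be algebraically closed of characteristic zero and let $n\geq2$. The divisor $P=\{x_1x_2+y_1y_2=1\}$ is rigid in setting (S).*

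*Proof.* The form $\omega$ is regular along $P$, so it restricts to a form $\omega_P$ on $k(P)$. The subfield

$$L=\{g\in k(P): dg\wedge\omega_P^{\,n-1}=0\}$$

does not depend on any choice of chart.

Suppose that $P$ is a cylinder in a chart $\mathbf x'$. Then it is defined by $y_1'=c$ for some $c\in k^\times$, and $\omega_P=\sum_{i\geq2}d\log x_i'\wedge d\log y_i'$. In this case $L=k(x_2',y_2',\dots,x_n',y_n')$, and $k(P)=L(x_1')$ is purely transcendental over $L$.

We now compute $L$ in the original chart. Put $a=x_1/x_2$ and $b=y_2/y_1$. By (5.2),

$$\omega=\tfrac12(d\log A\wedge d\log B-d\log a\wedge d\log b)+\sum_{i\geq3}d\log x_i\wedge d\log y_i.$$

The term $d\log A\wedge d\log B$ vanishes on $P$, where $A+B=1$. Hence $L$ is the algebraic closure in $k(P)$ of

$$L_0=k(a,b,x_3,y_3,\dots,x_n,y_n).$$

But $k(P)$ is the function field over $L_0$ of the smooth conic $ax_2^2+by_1^2=1$, so $L=L_0$. This conic has no $L$-point, because $(a,b)$ is ramified along $a=0$. Therefore $k(P)$ is not purely transcendental over $L$, a contradiction. ∎

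**Theorem 5.3.** *Let $\mathbb K$ have characteristic zero, let $\epsilon\in\mathbb K$ be transcendental over $\mathbb Q$, and let $n\geq2$. The automorphism $\Phi$ of (1.1) is wild in setting (S).*

*Proof.* Pass to the algebraic closure of $\mathbb K$, and extend to it the $\epsilon$-adic valuation of $\mathbb Q(\epsilon)$. By (1.1), the element $(\Phi(x_1)-x_1)/\epsilon$ has residue $2x_1(2B-G)/G$. This has a pole along $P=\{G=0\}$. The result follows from Lemma 5.2 and Proposition 3.3. ∎

## 6 Consequences for $q$-Division Rings

We finish by lifting our examples. Let $q\in\mathbb C$ be transcendental, and choose $\epsilon\in\mathbb C$ algebraically independent of $q$. Fix a fourth root $q^{1/4}$. Extend to $\mathbb C$ the $(q^{1/4}-1)$-adic valuation of $\mathbb Q(\epsilon)(q^{1/4})$. Its residue field $\mathbb K$ contains $\epsilon$ as a transcendental element, so Theorems 4.3 and 5.3 apply over $\mathbb K$.

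Consider any quantum Laurent polynomial ring over $\mathbb C$ whose parameters are powers of $q^{1/2}$. It has a Gauss valuation $\nu$, given by the least value of a coefficient. This is multiplicative, because the parameters reduce to 1 and the residue ring is an ordinary Laurent polynomial ring. It therefore extends to the division ring of fractions, with the same value group as on $\mathbb C$ and with commutative residue field. This is a valuation-theoretic form of the semi-classical limit used in [F, §4.1].

**Lemma 6.1.** *Let $\mathcal D$ be $D^{(n)}$ or $\mathbb C(z)_q(x,y)$, embedded in such a division ring. Suppose that its standard generators $\mathbf x$, including $z$ in the second case, have value zero and algebraically independent residues.*

*If $\Psi$ is a tame automorphism of $\mathcal D$, then $\Psi(\mathbf x)$ can be rescaled so that its residues form a tame chart of $\mathbb K(\bar{\mathbf x})$. The chart is taken in setting (S) in the first case and in setting (V) in the second.*

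*Proof.* We use induction on the number of factors of $\Psi$. Each new factor alters the current tuple of generators by a conjugation, a monomial substitution or a mutation.

Conjugation does not change residues. Indeed, the conjugating element can be rescaled to have value zero, and the residue field is commutative.

A monomial substitution reduces to a monomial move. In the case of $D^{(n)}$ its matrix is symplectic, because $q$ is not a root of unity.

For a mutation, rescale its factor to a quotient of primitive polynomials in the current rescaled generators. The residues of these generators are algebraically independent, so both polynomials have non-zero residue and the move reduces to a mutation. The same argument covers multiplication of a generator by an element of $\mathbb C(z)^\times$. ∎

**Theorem 6.2.** *The division rings $D^{(n)}$ for $n\geq2$, and $\mathbb C(z)_q(x,y)$, have wild automorphisms.*

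*Proof.* Let $f$ be as in Lemma 3.1, regarded as a function of $y$, and suppose that $xy=pyx$. Define an automorphism by

$$\psi(x)=f(p^{1/2}y)\,x,\qquad \psi(y)=y.$$

Since $f(y^{-1})=f(y)^{-1}$, we have

$$\psi\tau(x)=x^{-1}f(p^{1/2}y)^{-1}=f(p^{1/2}y^{-1})\,x^{-1}=\tau\psi(x).$$

By Theorem 2.1, $\psi$ restricts to an automorphism of the fixed ring $k_p(u,v)$. For the choices of $h$ below, $\psi(u)$ and $\psi(v)$ have value zero, and their residues are $\phi(u)$ and $\phi(v)$.

First take $k=\mathbb C(z)$, $p=q$, and $h$ as in Theorem 4.3 with $n=3$. Suppose that $\psi$ were tame on $k_q(u,v)\cong D$. Then Lemma 6.1 would make $\phi$ tame over $\mathbb K$, contrary to Theorem 4.3.

Next take $k=\mathbb C$, $p=q^{1/2}$ and $h=\lambda$. Adjoin variables $s,t$ which commute with $x,y$ and satisfy $st=p^{-1}ts$, and let $\psi$ fix them. The four elements (5.1) satisfy $x_iy_i=qy_ix_i$, and the two pairs commute with each other. They generate the $V$-invariant monomials in $u,v,s,t$. The division ring which they generate is therefore the fixed ring of $V$, and it is a copy of $D^{(2)}$.

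As in Lemma 5.1, $\psi$ commutes with $V$, and so it restricts to this copy of $D^{(2)}$. Extend it to $D^{(n)}$ by fixing the remaining pairs. The resulting automorphism reduces to $\Phi$, and hence it is wild by Lemma 6.1 and Theorem 5.3. ∎

## 7 Open Questions

Our methods leave several cases undecided.

1. Theorem 5.3 concerns the standard symplectic form. Which other integral forms admit wild automorphisms? The first case to consider is $d\log x_1\wedge d\log y_1+2\,d\log x_2\wedge d\log y_2$.
2. The symplectic example remains wild when variables are added. In setting (V), the divisor $P$ becomes a cylinder as soon as a new variable is added, so our test no longer applies to it. Are the automorphisms of Theorem 4.3 stably tame?
3. The proof of Theorem 6.2 uses the transcendence of $q$. Does the result hold whenever $q$ is not a root of unity?
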